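\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,dsfont,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{maincor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{definition}[lem]{Definition}
\newtheorem*{hyp}{Assumption (H$_k$): Good vertices}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathds 1}
\newcommand{\hG}{\widehat G}
\numberwithin{equation}{section}

\title[A recurrent phase for once-reinforced random walk]{A recurrent phase for once-reinforced random walk with an arbitrarily weak linear term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sidoravicius conjectured that once-reinforced random walk on $\ZZ^d$ is recurrent when the reinforcement is large, and that its range then grows like a ball. We prove both statements, in every dimension, after adding an arbitrarily weak linear reinforcement. For fixed parameters and all large times the range is close to the limit shape of first passage percolation. When $d\ge3$ the linear term alone leaves the walk transient, so the once-reinforcement drives a phase transition. The case with no linear term remains open.

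The proof rests on a random Schr\"odinger operator which the dynamics almost conserves. The tree of first entrances gives this operator a local spectral gap, and a multiscale induction controls the places where the gap fails.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be the walk on $\ZZ^d$ which starts at the origin and chooses each step with probability proportional to the weight of the edge, where an edge that has been crossed $k$ times has weight
\begin{equation}\label{eq:w}
w(k)=1+a\one\{k\ge1\}+bk .
\end{equation}
For $b=0$ this is the once-reinforced random walk (ORRW) of Davis \cite{davis}, and for $a=0$ it is the linearly reinforced random walk (LRRW). Sidoravicius conjectured that ORRW in $d\ge 3$ is transient for small $a$, while for large $a$ it is recurrent and its range is a growing ball-like aggregate (see \cite{beffara,kozma}). The first half was recently proved by Elboim and Kozma \cite{EK} for $d\ge6$ and by Collevecchio and Tarr\`es \cite{CT26} for $d\ge4$. The second half is open. Indeed, ORRW is not known to be recurrent for any $a>0$ in any dimension $d\ge2$.

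Here we prove the analogue of the second half for every $b>0$, however small. Let $\mathcal B\subseteq\mathbb R^d$ be the limit shape of first passage percolation with exponential edge weights of mean one (the Eden shape), and write $W[0,n]=\{W(0),\dots,W(n)\}$.

\begin{thm}\label{thm:1}
For every $d\ge2$ there are $a_0,\delta>0$ such that the following holds whenever $a\ge a_0$ and $a^{-\delta}\le b\le\log a$. Almost surely $W$ visits every vertex infinitely often, and for all sufficiently large $n$,
\[
\Big((1-a^{-1/4})\frac{\log n}{2b}\,\mathcal B\Big)\cap\ZZ^d\ \subseteq\ W[0,n]\ \subseteq\ (1+a^{-1/4})\frac{\log n}{2b}\,\mathcal B .
\]
In particular this holds for every fixed $b>0$ and all sufficiently large $a$.
\end{thm}

Disertori, Sabot and Tarr\`es \cite{DST} proved that LRRW on $\ZZ^d$, $d\ge3$, is almost surely transient when $b$ is small. This gives the following.

\begin{maincor}\label{cor:2}
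Let $d\ge3$ and let $b>0$ be sufficiently small. Then $W$ is almost surely transient for $a=0$, and almost surely recurrent for all $a\ge b^{-1/\delta}$.
\end{maincor}

\subsection{Sidoravicius' conjecture}
The recurrence in Theorem~\ref{thm:1} is not the known recurrence of strongly reinforced LRRW. On edges it has already crossed, $W$ moves like LRRW with unit increments and initial weights about $a/b$. This is far inside the transient phase, and increasing $a$ pushes it further in. The walk is confined because it has to wait before each first crossing, which is the mechanism behind the conjecture. The same waiting times produce the Eden shape.

Theorem~\ref{thm:1} does not prove the conjecture, which is the case $b=0$. Our threshold for $a$ diverges as $b\to0$. Also, the linear term changes the radius of the aggregate from the predicted $n^{1/(d+1)}$ to $\log n$. Heuristically, the two rates come from one formula. An edge at depth $s$ in the aggregate has been crossed about $\frac ab(e^{2bs}-1)$ times. Summing over a ball of radius $r$ gives $n\approx ar^{d+1}$ when $r\ll1/b$, and $\log n\sim 2br$ as $r\to\infty$.

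\subsection{Previous work}
Recurrence of ORRW for large $a$ is known on ladders and, more generally, on products of $\ZZ$ with a finite graph \cite{sellke,vervoort,KSS}. It is also known on trees with finite branching-ruin number \cite{KS,CKS}. On $\ZZ^d$, Bou-Rabee and Peres \cite{BP} showed that the range has size at least of order $n^{d/(d+1)}$ for every $a$, improving on \cite{CT25}. No matching upper bound is known. Shape theorems have been proved for simplified models whose rules refer to a fixed center, by Dembo, Groisman, Huang and Sidoravicius \cite{DGHS} and by Nguyen \cite{nguyen}. The rule \eqref{eq:w} is local and is homogeneous in space and in time.

For LRRW, recurrence at large $b$ is due to Sabot and Tarr\`es \cite{ST} and to Angel, Crawford and Kozma \cite{ACK}. Both proofs use that LRRW is partially exchangeable, and hence a mixture of Markov chains. Partial exchangeability is lost when $a\neq0$.

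\subsection{The method of proof}
We run the walk in continuous time, as in \cite{davis,ST}. Let $T_x$ be the time spent at $x$. An edge $\{x,y\}$ is first crossed when $T_x+T_y$ reaches an exponential threshold. From then on it is crossed at rate $J_{xy}e^{T_x+T_y}$, where $J_{xy}$ is a large constant. If the local times of all visited vertices grew at the same speed, the range would be exactly a first passage percolation ball. So the task is to show that they nearly do.

The starting point is that the potential
\[
V_x=\sum_y J_{xy}e^{T_y-T_x}
\]
(the sum is over the crossed edges) is almost conserved, whatever the walk does away from $x$. Hence the operator $H=V-J$ remembers the differences of local times across each edge at the moment it was first crossed. When a vertex is discovered it has less local time than its parent, so the remembered differences point towards the origin along the tree of first entrances. We deduce a Hardy inequality, and with it a spectral gap for $H$ in a typical box, valid at all times (\S\ref{sec:potential}). For LRRW the limit of $H$ is essentially the operator of Sabot, Tarr\`es and Zeng \cite{STZ}. First entrance paths are also central in \cite{ACK}.

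The gap fails at a positive density of places, and any of these might capture the walk. We deal with them by a multiscale induction modelled on that for Anderson localization \cite{FS,vDK}. Such an induction needs an a priori bound on the Green function of $H$, which usually comes from resampling the potential. Here the potential is generated by the walk and cannot be resampled. We show instead that, once the effective conductance from a vertex $y$ to a set is large, it grows at least like $e^{2T_y}$ (\S\ref{sec:tame}). A walk that stays near a defect therefore removes the bottlenecks around it one at a time (\S\ref{sec:step}).

Finally, in \S\ref{sec:sync} we evaluate the voltage of the evolving network at the position of the walk, an idea used on ladders in \cite{vervoort,KSS}. The decay of the Green function makes the errors summable, and shows that $T_0-T_x$ barely changes after $x$ is discovered.

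\subsection{Comparison with \texorpdfstring{\cite{EK}}{Elboim and Kozma}}
Both proofs are inductions on scales. The one in \cite{EK} compares the walk with Brownian motion, whereas the one here propagates decay of a Green function. Both have to treat distant boxes as independent although a single walk visits all of them. Elboim and Kozma do this with an adversary, the demon, and a product of supermartingales of which only one moves at a time. The bets of \S\ref{sec:bets} are a version of their product argument.

\subsection{Preliminaries}\label{sec:prelim}
We write $\|\cdot\|$ for the $\ell^\infty$ norm, $B(x,r)=\{y\in\ZZ^d:\|y-x\|\le r\}$ and $\Lambda(x,r)=B(x,r)\setminus\{0\}$. For $S\subseteq\ZZ^d$, $E(S)$ is the set of edges with an endpoint in $S$, and $\partial S$ is the outer vertex boundary. For $e=\{x,y\}$ put $|\nabla f(e)|=|f(x)-f(y)|$. The constants $C,c>0$ depend only on $d$.

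\smallskip
\emph{Continuous time.} Put $A=(1+a+b)/b$. Attach to the edges independent variables $\theta_e$ and $\Gamma_e$, where $\theta_e$ is exponential with mean $b$ and $\Gamma_e$ is Gamma with shape $A$ and rate one. Given these, define a process $X_t$ with $X_0=0$ and local times $T_x(t)=\int_0^t\one\{X_s=x\}\,ds$ as follows. For $e=\{x,y\}$ let $S_e=T_x+T_y$. At the time $\tau_e$ when $S_e$ reaches $\theta_e$, the process crosses $e$. We call this the \emph{opening} of $e$, and $e$ is \emph{open} from then on. While $X$ is at an endpoint of an open edge $e$, it crosses $e$ at rate
\[
c_e=\Gamma_ee^{S_e-\theta_e}=J_e\,g_xg_y,\qquad\text{where}\quad J_e=\Gamma_ee^{-\theta_e},\quad g_x=e^{T_x}.
\]
We call these crossings \emph{ordinary}. Put $c_e=0$ if $e$ is not open, and $c_x=\sum_{e\ni x}c_e$. We often omit the time from the notation.

The jump chain of $X$ has the law of $W$. To see this, condition only on the path up to time $t$. An edge at $X_t$ which is not open is then crossed at rate $1/b=w(0)/b$. If $e$ has been crossed $k\ge1$ times, then $\Gamma_e$ is conditionally Gamma with shape $A+k-1$ and rate $e^{S_e-\theta_e}$, so $e$ is crossed at rate $A+k-1=w(k)/b$. The total rate grows at most linearly in the number of jumps, so $X$ does not explode.

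Let $\tau_x$ be the time of the first visit to $x$. A vertex $y\neq 0$ is first entered from a neighbour $p(y)$, its \emph{parent}, through an edge $e_y$, and
\begin{equation}\label{eq:parent}
T_y(\tau_y)=0,\qquad T_{p(y)}(\tau_y)=\theta_{e_y}.
\end{equation}
We will also use the bound
\begin{equation}\label{eq:int}
\int_{\tau_e}^\infty c_e^{-1/2}\,dS_e\le2\,\Gamma_e^{-1/2}.
\end{equation}
By Chernoff's bound, $\PP(\Gamma_e\le sA)$ for $s<1$ and $\PP(\Gamma_e\ge sA)$ for $s>1$ are at most $(se^{1-s})^A$.

\smallskip
\emph{First passage percolation.} For a path $\gamma$ let $\theta(\gamma)=\sum_{e\in\gamma}\theta_e$, and let $\Theta(x)$ be the infimum of $\theta(\gamma)$ over paths from $0$ to $x$. The shape theorem \cite{richardson,kesten} says that there is a norm $\mu$, whose unit ball is $\mathcal B$, such that almost surely $\Theta(x)=b\mu(x)+o(\|x\|)$ as $x\to\infty$. Counting paths gives, for all $x$ and $n$,
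\begin{equation}\label{eq:paths}
\PP\Big(\exists\text{ a simple path $\gamma$ from $x$ with $n$ edges and }\theta(\gamma)\le\frac{bn}{20d}\Big)\le\frac{(n/10)^n}{n!}\le3^{-n}.
\end{equation}

\smallskip
\emph{Networks.} At each time the open edges form a finite connected network on the visited vertices. Let $\Delta f(x)=\sum_yc_{xy}(f(y)-f(x))$. For $U\subseteq\ZZ^d\setminus\{0\}$ let $G_U$ be the inverse of the restriction of $-\Delta$ to the visited vertices of $U$, extended by zero. It is symmetric, non-negative, positive semidefinite and increasing in $U$, and $G_U(x,y)\le G_U(x,x)$. For visited $y\in U$, the effective conductance $\CC(y,U)=1/G_U(y,y)$ between $y$ and $U^c$ is non-decreasing in time. The random walk on the network, started from $y$, exits $U$ at $z$ with probability $\omega_U(y,z)=\sum_wG_U(y,w)c_{wz}$. See \cite[Chapter~2]{LP} for these facts.

\smallskip
\emph{Martingales.} All martingales refer to the filtration in which the variables $\theta_e,\Gamma_e$ are known at time $0$. Suppose that $f_t:\ZZ^d\to\mathbb R$ is determined by these variables, the set of open edges and the local times, and is smooth in the local times. For a stopping time $\sigma$ and $t\ge\sigma$,
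\begin{equation}\label{eq:dynkin}
\begin{split}
f_t(X_t)-f_\sigma(X_\sigma)={}&\int_\sigma^t(\dot f_s+\Delta f_s)(X_s)\,ds+\sum_eM^e_t\\
&+\sum_{e:\,\sigma<\tau_e\le t}\big(f_{\tau_e}(X_{\tau_e})-f_{\tau_e-}(X_{\tau_e-})\big).
\end{split}
\end{equation}
Here $M^e$ is the compensated sum of the increments of $f$ over the ordinary crossings of $e$ after $\sigma$. It is a local martingale with $d\langle M^e\rangle=|\nabla f(e)|^2c_e\,dS_e$. At times after $\sigma$ when $e$ is open, we call $|\nabla f(e)|$ the \emph{amplitude} of $M^e$. The next lemma bounds the term $\dot f$ for voltages.

\begin{lem}\label{lem:dot}
Let $U\subseteq\ZZ^d\setminus\{0\}$ and suppose that $\Delta h_t=\psi$ at the visited vertices of $U$, where $\psi$ and the values of $h_t$ off $U$ do not depend on $t$. Then, between jumps,
\[
|\dot h_t(X_t)|\le\max\{|\nabla h_t(e)|:e\ni X_t\text{ open}\}.
\]
\end{lem}

\begin{proof}
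Let $v=X_t$. We may assume $v\in U$. We have $\dot c_e=c_e$ for $e\ni v$ and $\dot c_e=0$ otherwise. Differentiating $\Delta h=\psi$ gives
\[
\dot h(v)=\sum_wc_{vw}\big(G_U(v,v)-G_U(v,w)\big)\big(h(w)-h(v)\big).
\]
The coefficients of $h(w)-h(v)$ are non-negative and sum to one.
\end{proof}

\section{Setting up the induction}

We fix
\[
\kappa=20d,\qquad\delta=\kappa^{-5},\qquad L_0=\lfloor A^{1/\kappa^3}\rfloor,\qquad L_{k+1}=L_k^\kappa .
\]
From now on $a^{-\delta}\le b\le\log a$, and $a$ is large enough in terms of $d$. Then $a/\log a\le A\le a^2$, so $L_0$ is as large as we wish, and
\begin{equation}\label{eq:parameters}
L_2\le A^{1/40},\qquad A\le L_4,\qquad L_0^{-1/\kappa}\le b\le C\log L_0 .
\end{equation}

\subsection{Bets}\label{sec:bets}
The following notion replaces independence between distant boxes.

\begin{definition}
Let $S\subseteq\ZZ^d$ be finite. A bet in $S$ is a non-negative local martingale $Y$ of finite variation which jumps only at ordinary crossings of edges of $E(S)$, and for which $Y_0$ is a function of $(\theta_e,\Gamma_e)_{e\in E(S)}$. An event costs at most $p$ in $S$ if there is a bet $Y$ in $S$ with $\EE Y_0\le p$ such that, almost surely on the event, $Y_t\ge1$ for some $t$.
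\end{definition}

The event and the sizes of the jumps of $Y$ may depend on what happens outside $S$. A bet in $S$ is also a bet in any larger set. The next lemma is proved in the appendix.

\begin{lem}\label{lem:bets}
\begin{enumerate}[label=\textup{(\roman*)}]
\item An event that costs at most $p$ has probability at most $p$. An event determined by $(\theta_e,\Gamma_e)_{e\in E(S)}$ costs at most its probability in $S$.
\item Suppose that $\mathcal A_i$ costs at most $p_i$ in $S_i$, for finitely many $i$. Then $\bigcup\mathcal A_i$ costs at most $\sum p_i$ in $\bigcup S_i$. If the sets $E(S_i)$ are disjoint, then $\bigcap\mathcal A_i$ costs at most $\prod p_i$ in $\bigcup S_i$.
\item Let $M$ be the sum of the martingales $M^e$ of \eqref{eq:dynkin} over a fixed subset of $E(S)$, and let $\lambda,v,\beta>0$. Consider the event that, for some $t$, we have $|M_t|\ge\lambda$ and $\langle M\rangle_t\le v$, and all the amplitudes up to time $t$ are at most $\beta$. It costs at most $2\exp\big(-\frac14\min(\lambda^2/v,\lambda/\beta)\big)$ in $S$.
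\end{enumerate}
\end{lem}

\subsection{Good vertices}
For finite $U\subseteq\ZZ^d\setminus\{0\}$ and $y\in U$ define
\begin{equation}\label{eq:u}
\hG_U(y,w)=g_yG_U(y,w)g_w,\qquad
u_U(y)=\sum_{z\in\partial U\setminus\{0\}}\omega_U(y,z)\frac{g_y}{g_z}=\sum_{w,z}\hG_U(y,w)J_{wz},
\end{equation}
where the last sum is over the open edges $\{w,z\}$ with $w\in U$ and $z\in\partial U\setminus\{0\}$. Thus $u_U(y)$ is small when the network walk from $y$ tends to exit $U$ at the origin or at a vertex with much larger local time. If $F\ge0$, $F(0)=0$ and $\Delta(F/g)=0$ in $U$, then for visited $y\in U$,
\begin{equation}\label{eq:submean}
F(y)=\sum_{z\in\partial U}\omega_U(y,z)\frac{g_y}{g_z}F(z)\le u_U(y)\max_{\partial U}F .
\end{equation}

\begin{definition}
A vertex $x\neq0$ is $L$-good if, with $\Lambda=\Lambda(x,L)$, at all times $t\ge\tau_x$,
\[
u_\Lambda(x)\le e^{-\sqrt L}\qquad\text{and}\qquad\max_y\hG_\Lambda(x,y)\le e^{L^{1/3}}.
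\]
Otherwise it is $L$-bad. The origin is always $L$-good.
\end{definition}

\subsection{The induction base and step}

\begin{hyp}
For every $x$, the event that $x$ is $L_k$-bad costs at most $1/L_{k+8}$ in $B(x,2L_k)$.
\end{hyp}

\begin{lem}\label{lem:base}
Assumption $\mathrm{(H}_0)$ holds.
\end{lem}

\begin{thm}\label{thm:step}
For every $k\ge0$, $\mathrm{(H}_k)$ implies $\mathrm{(H}_{k+1})$.
\end{thm}

Lemma~\ref{lem:base} is proved in \S\ref{sec:potential}, and Theorem~\ref{thm:step} in \S\S\ref{sec:tame}--\ref{sec:step}. We deduce Theorem~\ref{thm:1} from them in \S\S\ref{sec:sync}--\ref{sec:proof}.

\section{The conserved potential}\label{sec:potential}

Let $V_x=c_x/g_x^2$ and let $H=-g^{-1}\Delta g^{-1}$, that is,
\[
(HF)(x)=V_xF(x)-\sum_{y:\,\{x,y\}\text{ open}}J_{xy}F(y).
\]
Then $H$ is positive semidefinite, and $\hG_U$ is the inverse of its restriction to the visited vertices of $U$. When an edge $e\ni x$ opens, $V_x$ jumps by $\Gamma_eg_x(\tau_e)^{-2}$. Hence
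\[
m_x(t)=V_x(t)-\sum_{e\ni x:\,\tau_e\le t}\Gamma_e\,g_x(\tau_e)^{-2}
\]
is continuous, $m_x(0)=0$, and
\begin{equation}\label{eq:Vbound}
V_x\le|m_x|+\sum_{e\ni x}\Gamma_e .
\end{equation}
Since $\Gamma_e=J_eg_x(\tau_e)g_y(\tau_e)$ for $e=\{x,y\}$, expanding the squares shows that for every $F$,
\begin{equation}\label{eq:frozen}
\langle F,HF\rangle=\sum_{e=\{x,y\}\text{ open}}\Gamma_e\Big(\frac{F(x)}{g_x(\tau_e)}-\frac{F(y)}{g_y(\tau_e)}\Big)^2+\sum_xm_xF(x)^2 .
\end{equation}
A term of the first sum never changes after it appears, and its coefficient is of order $A$. The next lemma shows that $m_x$ stays of order $\sqrt A$ forever.

\begin{lem}[Conservation]\label{lem:conserved}
Let $\lambda\ge10d$ and $\Gamma>0$. The event that $\Gamma_e\le\Gamma$ for all $e\ni x$ and $\sup_t|m_x(t)|>\lambda$ costs at most $2\exp(-c\lambda^2/(\Gamma+\lambda))$ in $\{x\}$.
\end{lem}

\begin{proof}
Let $f_t=g_x(t)^{-2}\one_{\{x\}}$. Differentiating $V_x=\sum_yJ_{xy}g_y/g_x$, where the sum is over open edges, gives
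\[
\dot m_x=g_x^{-2}\sum_yc_{xy}\big(\one\{X_t=y\}-\one\{X_t=x\}\big)=\Delta f_t(X_t).
\]
Apply \eqref{eq:dynkin} with $\sigma=0$ and let $M=\sum_{e\ni x}M^e$. We have $0\le f\le1$ and $\int|\dot f_s(X_s)|\,ds\le1$, and at most $2d$ openings contribute. Hence $|m_x+M|\le2d+2$ at all times.

Let $t$ be the first time that $|m_x|=\lambda$. Then $|M_t|\ge\lambda/2$, and by \eqref{eq:Vbound} we have $V_x\le\overline V:=2d\Gamma+\lambda$ up to time $t$. Since $\sum_{e\ni x}c_e\,dS_e\le dc_x$ as measures in time, integration by parts gives
\[
\langle M\rangle_t\le\int_0^tg_x^{-4}\,dc_x=V_x(t)e^{-2T_x(t)}+4\int_0^tV_xe^{-2T_x}\,dT_x\le2\overline V .
\]
The amplitudes are at most $1$, so Lemma~\ref{lem:bets}(iii) applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $x\neq0$, $L=L_0$ and $\Lambda=\Lambda(x,L)$. Consider the conditions
\begin{enumerate}[label=(\alph*)]
\item $A/2\le\Gamma_e\le2A$ for all $e\in E(\Lambda)$;
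\item $\sup_t|m_y(t)|\le A^{2/3}$ for all $y\in\Lambda$;
\item every simple path $\gamma$ in $\Lambda$ with $n\ge L^{2/\kappa}$ edges has $\theta(\gamma)\ge\sqrt n/\kappa$.
\end{enumerate}
In (c) we have $bn\ge\sqrt n$ by \eqref{eq:parameters}. So Lemmas~\ref{lem:bets} and~\ref{lem:conserved} and \eqref{eq:paths} show that the failure of one of the conditions costs at most
\[
CL^d\big(e^{-cA^{1/3}}+3^{-L^{2/\kappa}}\big)\le1/L_8
\]
in $B(x,2L)$. We assume (a)--(c), fix a time $t\ge\tau_x$, and check that the two bounds defining a good vertex hold.

Let $\Lambda'$ be the set of visited vertices of $\Lambda$, and let $F$ be supported on $\Lambda'$. For $y\in\Lambda'$ put $D(y)=F(y)-e^{-\theta_{e_y}}F(p(y))$. Keeping only the edges $e_y$ in \eqref{eq:frozen} and using \eqref{eq:parent},
\begin{equation}\label{eq:tree}
\langle F,HF\rangle\ge\tfrac12A\|D\|_2^2-A^{2/3}\|F\|_2^2 .
\end{equation}
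The sequence $y,p(y),p(p(y)),\dots$ reaches the origin, so it leaves $\Lambda$. Therefore $F(y)=\sum_zq(y,z)D(z)$, where $z$ runs over the terms of the sequence before it first leaves $\Lambda$, and $q(y,z)=e^{-\theta(\gamma)}$ for the part $\gamma$ of the sequence between $y$ and $z$. Put $q(y,z)=0$ for all other $z$. Always $q\le1$, and by (c), $q(y,z)\le\exp(-\|y-z\|^{1/2}/\kappa)$ when $\|y-z\|\ge L^{2/\kappa}$. So all row and column sums of $q$ are at most $CL^{2d/\kappa}=CL^{1/10}$, and Schur's test gives the Hardy inequality
\[
\|F\|_2\le CL^{1/10}\|D\|_2 .
\]
With \eqref{eq:tree} and \eqref{eq:parameters} this yields $H\ge AL^{-1/4}$ on $\ell^2(\Lambda')$.

In the other direction, $\langle F,HF\rangle\le\langle F,HF\rangle+\langle|F|,H|F|\rangle\le2\sum V_yF(y)^2$, so $H\le10dA$ by \eqref{eq:Vbound}. Hence $P=I-H/(10dA)$ has norm at most $1-L^{-1/4}/(10d)$ on $\ell^2(\Lambda')$. Also $P^n(x,y)=0$ for $n<\|x-y\|$. Thus
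\[
\hG_\Lambda(x,y)=\frac1{10dA}\sum_{n\ge0}P^n(x,y)\le\frac{L^{1/4}}A\exp\Big(-\frac{\|x-y\|}{10dL^{1/4}}\Big)\le1 .
\]
In \eqref{eq:u} we have $\|w-x\|=L$ and $J_{wz}\le2A$, so $u_\Lambda(x)\le CL^{d}e^{-cL^{3/4}}\le e^{-\sqrt L}$.
\end{proof}

\section{Growth of conductances}\label{sec:tame}

This section collects estimates that hold throughout a large box, including near its bad vertices. Fix $x$ and $L\ge L_0$, and put
\[
\Lambda=\Lambda(x,L),\qquad K=\log^3L,\qquad Q=e^{3K}.
\]

\begin{definition}
The box $B(x,2L)$ is tame if the following hold.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item For all $e\in E(B(x,2L))$ we have $\Gamma_e\ge1/L$ and $e^{-2K}\le J_e\le e^K$.
\item At all times, $V_y\le e^K$ for all $y\in B(x,2L)$, and $|T_y-T_z|\le3K$ for all $y,z\in B(x,2L)$ that are joined by an open edge.
\item Let $U$ be $\Lambda$, or $\Lambda$ with one vertex removed, and let $y\in U$. Let $\sigma$ be the first time that $y$ has been visited and $\CC(y,U)\ge Q$. Then for all $t\ge\sigma$,
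\[
\CC_t(y,U)\ge Q\exp\big(2T_y(t)-2T_y(\sigma)-1\big).
\]
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:tame}
The event that $B(x,2L)$ is not tame costs at most $L^{-\kappa^9}$ in $B(x,2L)$.
\end{prop}

\begin{proof}
By \eqref{eq:parameters} and Lemma~\ref{lem:conserved}, outside an event that costs at most
\[
CL^d\big(e^{-c\log^2L}+(e/L)^A+e^{-cAL}\big)\le\tfrac12L^{-\kappa^9},
\]
we have $\theta_e\le K$ and $A/L\le\Gamma_e\le AL$ for all $e\in E(B(x,2L))$, and $\sup_t|m_y|\le AL$ for all $y\in B(x,2L)$. Since $A\le L^{\kappa^4}$, this gives (T1) and, by \eqref{eq:Vbound}, $V_y\le e^K$. Across an open edge we then have $g_z/g_y\le V_y/J_{yz}\le e^{3K}$, which completes (T2).

For (T3), fix $U$ and $y$, and write $\CC=\CC(y,U)$. Let $h=\CC\,G_U(y,\cdot)$. It takes values in $[0,1]$, equals $1$ at $y$, vanishes off $U$, and minimises the energy $\sum_ec_e|\nabla h(e)|^2$ under the last two constraints. The minimal energy is $\CC$. So, while $X_t=v$,
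\[
\dot\CC=\sum_wc_{vw}\big(h(w)-h(v)\big)^2,\qquad
\Delta(h^2)(v)=\dot\CC+2h(v)\Delta h(v)=\dot\CC-2\CC\one\{v=y\}.
\]
For $f=h^2/\CC$ it follows that
\begin{equation}\label{eq:growth}
(\dot f+\Delta f)(v)\le\frac{\dot\CC}{\CC}-2\cdot\one\{v=y\}+\frac{2|\dot h(v)|}{\CC}.
\end{equation}
We use \eqref{eq:dynkin} from time $\sigma$. After $\sigma$ we have $0\le f\le1/Q$, and only the at most $2d|U|$ edges of $E(U)$ contribute. Also $\log\CC$ can only increase at an opening. So, with $M=\sum_{e\in E(U)}M^e$, integrating \eqref{eq:growth} gives
\begin{equation}\label{eq:growth2}
\log\frac{\CC_t}{\CC_\sigma}-2\big(T_y(t)-T_y(\sigma)\big)\ge-\frac{1+2d|U|}Q-\int_\sigma^t\frac{2|\dot h_s(X_s)|}{\CC_s}\,ds-|M_t| .
\end{equation}
Every open edge satisfies $|\nabla h(e)|\le(\CC/c_e)^{1/2}$. By Lemma~\ref{lem:dot} for $U\setminus\{y\}$, \eqref{eq:int} and (T1), the integral in \eqref{eq:growth2} is at most
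\[
2Q^{-1/2}\sum_{e\in E(U)}2\,\Gamma_e^{-1/2}\le8d|U|\sqrt{L/Q}.
\]
So the first two terms on the right of \eqref{eq:growth2} are each at least $-1/4$. The amplitudes of $M$ are at most $1/Q$, and $|\nabla f|\le2|\nabla h|/\CC$ gives $\langle M\rangle_t\le\int_\sigma^t4\dot\CC\,\CC^{-2}\,ds\le4/Q$. By Lemma~\ref{lem:bets}(iii), $\sup_t|M_t|\le1/2$ outside an event that costs at most $2e^{-Q/64}$. Summing over the at most $|\Lambda|^2$ pairs $(U,y)$ finishes the proof.
\end{proof}

\section{Removing bottlenecks}\label{sec:step}

In this section we prove Theorem~\ref{thm:step}. Put $\ell=L_k$ and $L=L_{k+1}$, fix $x\neq0$, and keep the notation $\Lambda,K,Q$ of \S\ref{sec:tame}. Let $Z$ be the set of $\ell$-bad vertices of $\Lambda$. The main part of the argument is the following deterministic statement.

\begin{prop}\label{prop:step}
If $B(x,2L)$ is tame and $|Z|\le\ell^{d+1}$, then $x$ is $L$-good.
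\end{prop}

We assume these two hypotheses in the next two lemmas. At a given time, call a vertex $v$ \emph{deep} if $T_v\ge3K$, and \emph{shallow} otherwise. An edge is shallow if it has a shallow endpoint. By (T1), an open edge of $E(\Lambda)$ which is not shallow has conductance at least $e^{4K}$. A series of at most $|\Lambda|$ such edges therefore has conductance at least $Q$.

\begin{lem}[Few bottlenecks]\label{lem:few}
At any time, every visited $y\in\Lambda$ is joined to $\Lambda^c$ by an open path with at most $\ell^{3d+3}$ shallow edges.
\end{lem}

\begin{proof}
Let $v\in\Lambda\setminus Z$ be visited, and let $U=\Lambda(v,\ell)$. Since $u_U(v)\le1/e$, the probability measure $\omega_U(v,\cdot)$ charges either the origin or a vertex $z$ with $T_z\ge T_v+1$. So $v$ is joined to such a vertex by an open path with at most $n=(2\ell+1)^d$ edges. Call this path an \emph{ascent}.

Starting from a visited $v\in\Lambda$, concatenate ascents until the path leaves $\Lambda$ or the next ascent would have to start in $Z$. This ends after finitely many steps, because the local time increases by at least one at each step. After $j$ ascents the local time is at least $j$, so by (T2) it is at least $j-3Kn$ throughout the next ascent. Hence only the first $\lceil3K(n+1)\rceil$ ascents can contain shallow edges, and the whole path has at most $s_0=\ell^{2d+1}$ of them.

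For visited $v$ let $\rho(v)$ be the least number of shallow edges on an open path from $v$ to $\Lambda^c$. It is finite because $0\in\Lambda^c$. We have just shown that every value of $\rho$ is within $s_0$ of $0$ or of $\rho(z)$ for some visited $z\in Z$. Since $\rho$ changes by at most one across an open edge, it takes all the values $1,\dots,\rho(y)$. Therefore $\rho(y)\le s_0+|Z|(2s_0+1)\le\ell^{3d+3}$.
\end{proof}

\begin{lem}[A priori bound]\label{lem:apriori}
At all times, $\hG_U(y,w)\le e^{L^{1/3}}$ for all $U\subseteq\Lambda$ and all $y,w$.
\end{lem}

\begin{proof}
By monotonicity in $U$ and positive semidefiniteness, it is enough to bound
\[
\hG_\Lambda(y,y)=e^{2T_y}/\CC(y,\Lambda)
\]
for visited $y\in\Lambda$. Apply Lemma~\ref{lem:few} at time $\tau_y$. It gives a simple open path $\gamma$ from $y$, with only its last vertex outside $\Lambda$, which has at most $s=2\ell^{3d+3}$ shallow vertices. We keep $\gamma$ fixed. Let $t_j$ be the first time that $T_y=10Kj$, and let $\sigma$ be the first time that $\CC(y,\Lambda)\ge Q$. These times may be infinite.

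We claim that if $j\ge1$ and $t_{j+1}<\sigma$, then some vertex of $\gamma$ is shallow at time $t_j$ and deep at time $t_{j+1}$. Since $t_j<\sigma$, the path $\gamma$ has a shallow vertex at time $t_j$. Let $w$ be the first one. By (T2), $y$ and its successor on $\gamma$ are deep, so the predecessor $v$ of $w$ lies in $\Lambda\setminus\{y\}$. The part of $\gamma$ from $y$ to $v$ is deep, so $\CC_{t_j}(y,\Lambda\setminus\{v\})\ge Q$. By (T3),
\[
\CC_{t_{j+1}}(y,\Lambda\setminus\{v\})\ge Qe^{20K-1}.
\]
On the other hand $\CC(y,\Lambda\setminus\{v\})\le\CC(y,\Lambda)+c_v$, as one sees by changing the energy minimiser for $\Lambda$ to zero at $v$. Hence $c_v\ge e^{20K}$ at time $t_{j+1}$. As $c_v=V_ve^{2T_v}$, (T2) gives $T_v\ge9K$ and then $T_w\ge6K$. This proves the claim.

A deep vertex stays deep, so $t_{s+2}<\sigma$ is impossible. Thus $T_y(t)\le10K(s+2)$ for all $t\le\sigma$. For $\tau_y\le t<\sigma$, the path $\gamma$ and (T1) give $\CC(y,\Lambda)\ge1/(L|\Lambda|)\ge e^{-K}$. For $t\ge\sigma$ we use (T3) with $U=\Lambda$. In both cases
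\[
\log\hG_\Lambda(y,y)\le20K(s+2)+K\le\ell^{3d+4}\le L^{1/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Fix $t\ge\tau_x$. By Lemma~\ref{lem:apriori} it remains to bound $u_\Lambda(x)$. That lemma, \eqref{eq:u} and (T1) give $u_U\le e^{2L^{1/3}}$ for all $U\subseteq\Lambda$. Let $F$ equal $u_\Lambda$ on $\Lambda$, $0$ at the origin, and $1$ elsewhere. Then $\Delta(F/g)=0$ in $\Lambda$, and $F$ vanishes at the unvisited vertices of $\Lambda$.

Since $|Z|\le L^{3/40}$, there is an integer $r$ such that $[r-L^{0.9},r+L^{0.9}]$ is contained in $[0,L]$ and contains none of the numbers $\|z-x\|$, $z\in Z$. For every $y$ with $\big|\|y-x\|-r\big|\le\frac12L^{0.9}$, \eqref{eq:submean} for $U=\Lambda(y,\ell)$ gives
\[
F(y)\le e^{-1}\max_{B(y,\ell+1)}F .
\]
As $\ell\le L^{1/40}$, this can be iterated $\lceil L^{0.8}\rceil$ times from any $y$ with $\|y-x\|=r+1$. So $F\le\exp(2L^{1/3}-L^{0.8})$ on $\partial\Lambda(x,r)$. Using \eqref{eq:submean} once more, for $U=\Lambda(x,r)$,
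\[
u_\Lambda(x)=F(x)\le\exp(4L^{1/3}-L^{0.8})\le e^{-\sqrt L}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
If $|Z|>\ell^{d+1}$, then $Z$ contains $2\kappa+1$ vertices $z_i$ at mutual distances more than $5\ell$. The boxes $B(z_i,2\ell)$ lie in $B(x,2L)$ and have disjoint edge sets. By (H$_k$) and Lemma~\ref{lem:bets}(ii), the event $|Z|>\ell^{d+1}$ costs at most
\[
\big(|\Lambda|/L_{k+8}\big)^{2\kappa+1}\le L_{k+8}^{-\kappa-1/2}\le\tfrac12L_{k+9}^{-1}
\]
in $B(x,2L)$. Propositions~\ref{prop:tame} and~\ref{prop:step} now give (H$_{k+1}$).
\end{proof}

\section{Synchronisation of local times}\label{sec:sync}

We now know that (H$_k$) holds for all $k$. For a vertex $x$ with $\tau_x<\infty$ define
\[
\alpha(x)=T_0(\tau_x),\qquad\eta(x)=\sup_{t\ge\tau_x}\big|T_0(t)-T_x(t)-\alpha(x)\big| ,
\]
and put $\eta(x)=0$ if $\tau_x=\infty$. Thus $\alpha(x)$ is the time at which $x$ is discovered, read on the clock of the origin, and $\eta(x)$ measures how far the two clocks drift apart afterwards. The goal of this section is the following.

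\begin{thm}\label{thm:sync}
Almost surely, for all sufficiently large $n$, every simple path $\gamma$ from the origin with $n$ edges satisfies $\sum_{x\in\gamma}\eta(x)\le A^{-1/3}n$.
\end{thm}

\subsection{The voltage martingale}
Fix $x\neq0$. For $t\ge\tau_x$ let $h_t=G_{\ZZ^d\setminus\{0\}}(x,\cdot)$, the voltage of the unit current from $x$ to $0$. Then
\[
\Delta h_t=\one_{\{0\}}-\one_{\{x\}},\qquad c_e|\nabla h_t(e)|\le1,\qquad0\le h_t\le h_t(x)\le h_{\tau_x}(x).
\]
Apply \eqref{eq:dynkin} to $h$ with $\sigma=\tau_x$, and let $M^e$ be the resulting martingales. Define
\[
\overline h_e=\sup_{t\ge\tau_x}\max_{z\in e}h_t(z),\qquad\beta_e=\overline h_e+2\big(\overline h_e/\Gamma_e\big)^{1/2},
\]
with all these quantities equal to zero if $\tau_x=\infty$. For an open edge,
\[
|\nabla h(e)|\le\min(\overline h_e,1/c_e)\le(\overline h_e/c_e)^{1/2}.
\]
By \eqref{eq:int}, the integral of $|\nabla h(e)|\,dS_e$ over the times when $e$ is open is at most $2(\overline h_e/\Gamma_e)^{1/2}$. It follows that the amplitude of $M^e$ and $\langle M^e\rangle_\infty$ are both at most $\beta_e$. In \eqref{eq:dynkin}, the integral of $\Delta h_s(X_s)$ equals $T_0(t)-T_x(t)-\alpha(x)$. The opening of $e$ contributes at most $\overline h_e$, and the term $\dot h$ is bounded by Lemma~\ref{lem:dot}. The left-hand side is at most $h_{\tau_x}(x)\le\sum_e\beta_e$ in absolute value. Hence
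\begin{equation}\label{eq:eta}
\eta(x)\le2\sum_e\beta_e+\sup_t\Big|\sum_eM^e_t\Big| .
\end{equation}

Let $N_k=L_{k+1}^4$ and $E_k=E(B(x,N_k))$.

\begin{definition}
A vertex $x\neq0$ is $k$-clean if the following hold.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item Every vertex of $B(x,N_k)$ is $L_k$-good, and $\Gamma_e\ge A/L_k$ for all $e\in E_k$.
\item If $\sum_{e\in E_k}\beta_e\le N_k^{d+2}/A$, then $\sup_t|\sum_{e\in E_k}M_t^e|\le N_k^{d+3}/\sqrt A$.
\item If $k\ge1$ and $\sum_{e\in E_k\setminus E_{k-1}}\beta_e\le e^{-L_k}$, then $\sup_t|\sum_{e\in E_k\setminus E_{k-1}}M_t^e|\le e^{-L_k/3}$.
\end{enumerate}
The origin is $k$-clean for all $k$.
\end{definition}

By Lemma~\ref{lem:bets}(iii), the failures of (C2) and (C3) each cost at most $2e^{-L_k}$. Together with (H$_k$), this shows that the event that $x$ is not $k$-clean costs at most
\begin{equation}\label{eq:clean}
CN_k^d\big(L_{k+8}^{-1}+(e/L_k)^A\big)+4e^{-L_k}\le L_{k+7}^{-1}\qquad\text{in }B(x,2N_k).
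\end{equation}

\begin{lem}\label{lem:clean}
If $x$ is $j$-clean for all $j\ge k$, then $\eta(x)\le L_{k+2}/\sqrt A$.
\end{lem}

\begin{proof}
We may assume $x\neq0$ and $\tau_x<\infty$. Write $L=L_k$. For a vertex $z$ let $\ell(z)=L_j$, where $j\ge k$ is minimal with $\|z-x\|\le N_j$. Then $z$ is $\ell(z)$-good, and $\ell(z)\le\|z-x\|^{1/4}$ whenever $\|z-x\|\ge L^4$.

Fix $t\ge\tau_x$ and let $F(z)=g_xg_zh(z)$. This function is finitely supported, vanishes at the origin, and is at least $h$. Let $z\neq0$ be visited and let $U=\Lambda(z,\ell(z))$. We have $h(z)=G_U(z,x)+\sum_w\omega_U(z,w)h(w)$, and so
\begin{equation}\label{eq:resolvent}
F(z)\le\hG_U(z,x)+e^{-\sqrt{\ell(z)}}\max_{B(z,\ell(z)+1)}F .
\end{equation}
The first term vanishes unless $\|z-x\|\le\ell(z)$, which forces $\ell(z)=L$. It is therefore always at most $e^{L^{1/3}}$, and $\max F\le2e^{L^{1/3}}$. If $r=\|z-x\|\ge N_k$, we can iterate \eqref{eq:resolvent} at least $r^{3/4}/5$ times while the distance from $x$ stays in $[r/2,2r]$, where the first term vanishes. Hence
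\begin{equation}\label{eq:far}
h_t(z)\le2\exp\big(L^{1/3}-r^{3/4}/5\big)\le e^{-\sqrt r}\qquad\text{for }r=\|z-x\|\ge N_k .
\end{equation}
Next take $t=\tau_x$ and $z=x$ in \eqref{eq:resolvent}, so that $g_x=1$. There is an open path from $x$ to $U^c$ with at most $(2L+1)^d$ edges, each of conductance at least $A/L$ by (C1). Thus for all $t\ge\tau_x$,
\begin{equation}\label{eq:near}
\max h_t\le h_{\tau_x}(x)\le(2L+1)^dL/A+2\exp\big(L^{1/3}-\sqrt L\big)\le N_k/A ,
\end{equation}
where we used $A\le L^{\kappa^4}$.

By \eqref{eq:near} and (C1), $\beta_e\le3N_k/A$ on $E_k$, so $\sum_{E_k}\beta_e\le N_k^{d+2}/A$. For $j>k$ and $e\in E_j\setminus E_{j-1}$, \eqref{eq:far} gives $\overline h_e\le e^{-L_j^2}$, so $\sum_{E_j\setminus E_{j-1}}\beta_e\le e^{-L_j}$. Now (C2), (C3) and \eqref{eq:eta} give
\[
\eta(x)\le\frac{2N_k^{d+2}}A+\frac{N_k^{d+3}}{\sqrt A}+3\sum_{j>k}e^{-L_j/3}\le\frac{N_k^{d+4}}{\sqrt A}\le\frac{L_{k+2}}{\sqrt A}.\qedhere
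\]
\end{proof}

\subsection{Clean vertices along paths}

\begin{lem}\label{lem:animal}
Almost surely, for all sufficiently large $n$ and all $k\ge0$, every simple path from the origin with $n$ edges has fewer than $n/L_{k+4}$ vertices which are not $k$-clean.
\end{lem}

\begin{proof}
Suppose that this fails for a pair $(n,k)$, and let $j=\lceil n/L_{k+5}\rceil$. Since $L_{k+4}(10N_k+1)^d\le L_{k+5}$, we can choose $j$ vertices of the path which are not $k$-clean and are at mutual distances more than $5N_k$. List them as $x_1,\dots,x_j$ in the order of the path, and put $x_0=0$. Then $\sum_i\|x_i-x_{i-1}\|_1\le n$. The number of sequences with this property is at most
\[
2^{dj}\binom{n+dj}{dj}\le(CL_{k+5})^{dj}\le L_{k+6}^j .
\]
By \eqref{eq:clean} and Lemma~\ref{lem:bets}, the pair $(n,k)$ fails with probability at most $(L_{k+6}/L_{k+7})^j\le L_{k+6}^{-j}$. The sum over $n$ is at most $2L_{k+5}/L_{k+6}$, which is summable in $k$. By the Borel--Cantelli lemma only finitely many pairs fail.
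\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sync}]
Let $\gamma$ be a path to which Lemma~\ref{lem:animal} applies. All its vertices are $j$-clean once $L_{j+4}\ge n$. For $x\in\gamma$ let $k(x)$ be the least $k$ such that $x$ is $j$-clean for all $j\ge k$. If $k(x)=k+1$ then $x$ is not $k$-clean. Since $\eta(0)=0$, Lemma~\ref{lem:clean} and \eqref{eq:parameters} give
\[
\sum_{x\in\gamma}\eta(x)\le\frac n{\sqrt A}\Big(L_2+\sum_{k\ge0}\frac{L_{k+3}}{L_{k+4}}\Big)\le A^{-1/3}n.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:proof}

All statements in this section hold almost surely, and the implicit constants may be random and may depend on $a$ and $b$. Let $\epsilon=\frac12a^{-1/4}$, and note that $A^{-1/3}\le\epsilon b/\kappa$. By Theorem~\ref{thm:sync}, $\eta$ is finite everywhere. By the same theorem and \eqref{eq:paths}, if $\|x\|$ is large then every simple path $\gamma$ from $0$ to $x$ satisfies
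\begin{equation}\label{eq:relative}
\sum_{y\in\gamma}\eta(y)\le\epsilon\,\theta(\gamma).
\end{equation}
By \eqref{eq:parent}, every visited $y\neq0$ satisfies $\alpha(y)\ge\alpha(p(y))+\theta_{e_y}-\eta(p(y))$. Summing along the ancestors of a visited vertex $x$ of large norm gives
\begin{equation}\label{eq:lower}
\alpha(x)-\eta(x)\ge(1-\epsilon)\Theta(x).
\end{equation}

We first prove recurrence. If $T_0$ were bounded, then by \eqref{eq:lower} only finitely many vertices would be visited. Each of them satisfies $T_x\le T_0+\eta(x)$, which contradicts $\sum_xT_x(t)=t$. So $T_0\to\infty$. Since $\eta(x)<\infty$, we get $T_x\to\infty$ for every visited $x$, and then all the edges at $x$ eventually open. Thus $T_x\to\infty$ for all $x\in\ZZ^d$, and every vertex is visited infinitely often.

We turn to the shape. For any edge $e=\{y,z\}$ we have $T_y(\tau_z)\le\theta_e$, and therefore $\alpha(z)\le\alpha(y)+\theta_e+\eta(y)$ (this is trivial if $\tau_z<\tau_y$). Sum this along a simple path from $0$ to $x$, use \eqref{eq:relative}, and take the infimum over paths. Together with \eqref{eq:lower} and the shape theorem, this gives
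\begin{equation}\label{eq:alpha}
(1-\epsilon-o(1))\,b\mu(x)\le\alpha(x)\le(1+\epsilon+o(1))\,b\mu(x)\qquad\text{as }x\to\infty .
\end{equation}

It remains to relate $T_0$ to the number $n(t)$ of jumps up to time $t$. By \eqref{eq:alpha}, the open edges lie within distance $O(T_0)$ of the origin. So their number, and the sum of $\Gamma_e$ over them, are $O(T_0^d)$. By \eqref{eq:lower}, $\max_xT_x\le T_0+O(1)$, while $T_y\ge T_0-O(1)$ for a neighbour $y$ of the origin. The compensator of the number of ordinary crossings therefore satisfies
\[
\sum_{e\text{ open}}(c_e-\Gamma_e)=\exp\big(2T_0+O(\log T_0)\big).
\]
A counting process whose compensator is continuous and tends to infinity is asymptotic to it. Hence $T_0(t)=(\frac12+o(1))\log n(t)$.

A vertex $x$ has been visited by time $t$ if $\alpha(x)<T_0(t)$, and only if $\alpha(x)\le T_0(t)$. Since $(1-2\epsilon)(1+\epsilon)<1<(1+2\epsilon)(1-\epsilon)$, the two inclusions follow from \eqref{eq:alpha}.\qed

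\appendix
\section{Martingale estimates}

\begin{proof}[Proof of Lemma~\ref{lem:bets}]
A bet with $\EE Y_0\le p$ is a non-negative supermartingale, so it reaches $1$ with probability at most $p$. For an event determined by $(\theta_e,\Gamma_e)_{e\in E(S)}$, take $Y_t$ to be its indicator for all $t$. This proves (i).

In (ii), the sum of the bets handles the union. For the intersection, stop each bet when it first reaches $[1,\infty)$, and multiply them. The factors have finite variation and no common jumps, so the product is a local martingale. Their initial values are independent, so the product has initial expectation at most $\prod p_i$. On $\bigcap\mathcal A_i$ it is eventually at least $1$.

Part (iii) follows the proof of Freedman's inequality \cite{freedman}. Let $\xi_e(s)$ be the jump that $M$ would make if $e$ were crossed at time $s$. For $\zeta\in\mathbb R$ the stochastic exponential
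\[
Y^\zeta_t=\exp\Big(\zeta M_t-\sum_e\int_0^t\big(e^{\zeta\xi_e}-1-\zeta\xi_e\big)c_e\,dS_e\Big)
\]
is a bet in $S$ with $Y^\zeta_0=1$. Take $\zeta=\min(\lambda/(2v),1/\beta)$. We have $e^s-1-s\le s^2$ for $|s|\le1$. So at a time $t$ as in the statement,
\[
Y_t^\zeta+Y_t^{-\zeta}\ge e^{\zeta\lambda-\zeta^2v}\ge e^{\zeta\lambda/2}.
\]
Thus $e^{-\zeta\lambda/2}(Y^\zeta+Y^{-\zeta})$ is the required bet.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACK} O.~Angel, N.~Crawford and G.~Kozma. Localization for linearly edge reinforced random walks. \emph{Duke Math. J.} 163 (2014).

\bibitem{beffara} V.~Beffara. Habilitation thesis, 2011.

\bibitem{BP} A.~Bou-Rabee and Y.~Peres. Once-reinforced random walk on $\ZZ^d$ has range exponent at least $d/(d+1)$. arXiv:2610.00090.

\bibitem{CKS} A.~Collevecchio, D.~Kious and V.~Sidoravicius. The branching-ruin number and the critical parameter of once-reinforced random walk on trees. \emph{Comm. Pure Appl. Math.} 73 (2020).

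\bibitem{CT25} A.~Collevecchio and P.~Tarr\`es. Once-reinforced and self-interacting random walks beyond exchangeability. arXiv:2509.04318.

\bibitem{CT26} A.~Collevecchio and P.~Tarr\`es. Transience and diffusion for once-reinforced random walk on periodic lattices. arXiv:2612.32408.

\bibitem{davis} B.~Davis. Reinforced random walk. \emph{Probab. Theory Related Fields} 84 (1990).

\bibitem{DGHS} A.~Dembo, P.~Groisman, R.~Huang and V.~Sidoravicius. Averaging principle and shape theorem for a growth model with memory. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{DST} M.~Disertori, C.~Sabot and P.~Tarr\`es. Transience of edge-reinforced random walk. \emph{Comm. Math. Phys.} 339 (2015).

\bibitem{vDK} H.~von Dreifus and A.~Klein. A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124 (1989).

\bibitem{EK} D.~Elboim and G.~Kozma. Once-reinforced random walk in high dimensions. arXiv:2601.17972.

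\bibitem{freedman} D.~Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3 (1975).

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88 (1983).

\bibitem{kesten} H.~Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, 1986.

\bibitem{KSS} D.~Kious, B.~Schapira and A.~Singh. Once reinforced random walk on $\ZZ\times\Gamma$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

\bibitem{KS} D.~Kious and V.~Sidoravicius. Phase transition for the once-reinforced random walk on $\ZZ^d$-like trees. \emph{Ann. Probab.} 46 (2018).

\bibitem{kozma} G.~Kozma. Reinforced random walk. In \emph{European Congress of Mathematics, Krak\'ow 2012}, Eur. Math. Soc., 2013.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

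\bibitem{nguyen} T.-M.~Nguyen. Shape theorem for excited random walks on the integer lattice. arXiv:2610.07724.

\bibitem{richardson} D.~Richardson. Random growth in a tessellation. \emph{Proc. Cambridge Philos. Soc.} 74 (1973).

\bibitem{ST} C.~Sabot and P.~Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{STZ} C.~Sabot, P.~Tarr\`es and X.~Zeng. The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.} 45 (2017).

\bibitem{sellke} T.~Sellke. Recurrence of reinforced random walk on a ladder. \emph{Electron. J. Probab.} 11 (2006).

\bibitem{vervoort} M.~Vervoort. \emph{Games, walks and grammars}. PhD thesis, University of Amsterdam, 2000.

\end{thebibliography}

\end{document}
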